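\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}

\title{The Marvizi--Melrose invariants are spectral invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent In [7] S. Marvizi and R. Melrose attached a sequence of geometric
invariants to a convex planar domain, and showed that under an extra
hypothesis these can be read off from the spectrum of the Laplacian.
The setting is as follows. An \emph{oval} is a bounded convex domain
$\Omega\subset\mathbb R^2$ whose boundary is $C^\infty$ and has positive
curvature. We write $\ell$ for its perimeter, $x(s)$ for the boundary
parametrized by arc length, and $\rho(s)$ for the radius of curvature. The
Dirichlet eigenvalues are $\lambda_j^2$, with $\lambda_j>0$, and the wave trace is
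the distribution $w(t)=\sum_j\cos(\lambda_jt)$. Periodic billiard orbits are
allowed to be traversed several times. A \emph{$q$-gon} is a periodic orbit
with $q$ reflections which goes once around the boundary, and
$\cL_q=\cL_q(\Omega)$ is the set of lengths of $q$-gons. The following facts
are known for every oval.

\smallskip
\noindent$\bullet$ The singular support of $w$ in $(0,\ell)$ lies in the
closure of the set of lengths of periodic orbits. This is the Poisson
relation of [1] and [3].

\smallskip
\noindent$\bullet$ There are numbers $c_k=c_k(\Omega)$, the
Marvizi--Melrose invariants, such that for each $N$ we have, uniformly for
$t\in\cL_q$,
\[
t=\ell+\sum_{k=1}^{N}c_kq^{-2k}+O_N(q^{-2N-2}). \tag{1}
\]
Up to sign, they are the Taylor coefficients of Mather's $\beta$-function at
$0$. The first two are (see [7] and [10])
\[
c_1=-\frac{I^3}{24},\qquad c_2=\frac{I^4J}{17280},\qquad\text{where}\quad
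I=\int_0^\ell\frac{ds}{\rho^{2/3}},\quad
J=\int_0^\ell\frac{9+8\rho'^2}{\rho^{4/3}}\,ds. \tag{2}
\]

\smallskip
\noindent$\bullet$ Let $q$ be large. For each $s$ there is a unique billiard
path with $q$ chords which starts and ends at $x(s)$ and goes once around in
the positive direction. Its length $L_q(s)$ is smooth in $s$, and the path is
a $q$-gon exactly when $L_q'(s)=0$. Suppose that an open subinterval of
$(0,\ell)$ contains $\cL_q$, and contains the length of no periodic orbit other
than the $q$-gons. Then on this interval, modulo a smooth function,
\[
w(t)=\operatorname{Re}\Big(\omega_q\int_0^\infty\!\!\int_0^\ell
e^{i\xi(t-L_q(s))}\,\xi^{1/2}\,b(t,\xi,s)\,ds\,d\xi\Big). \tag{3}
\]
Here $|\omega_q|=1$, and $b$ is a classical symbol of order $0$ in $\xi$,
depending on $q$, whose principal part $b_0(t,s)$ is positive. This is
Proposition 6.11 of [7]; see also [4].

\smallskip
The spectrum does not say which singularities of $w$ belong to the $q$-gons.
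Other orbits may add singularities among them, or cancel them. To exclude
this, Marvizi and Melrose imposed the ``non-coincidence condition''
\[
\text{$\ell$ is not a limit from below of lengths of orbits going around
more than once,} \tag{4}
\]
and proved that the $c_k$ are spectral invariants among ovals satisfying (4).
The condition holds for a dense set of ovals, for analytic ovals, and for
ovals near a disc. This left open whether (4) always holds, and whether the
$c_k$ are spectral invariants of all ovals. For generic ovals V. Petkov and
L. Stoyanov [8] showed that every length is a singularity of $w$. For nearly
circular ovals H. Hezari and S. Zelditch [4] established (3) for all $q\ge2$,
and used it to prove that ellipses of small eccentricity are determined by
their spectra. In the other direction, I. Koval and A. Vig [6] constructed
ovals in which distinct orbits cancel in $w$ to any prescribed finite order.

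We shall see that (4) can fail, but that the $c_k$ are spectral invariants
nevertheless. In fact the spectrum determines almost all of the sets $\cL_q$
exactly, and it does so even if many eigenvalues are altered. Call a set $\cQ$
of natural numbers \emph{sparse} if
$\#\{q\in\cQ:\ q\le Q\}\ll_\epsilon Q^\epsilon$ for every $\epsilon>0$. Implied
constants may depend on the ovals throughout.

\medskip
\noindent\textbf{Theorem.} \emph{Let $\Omega$ be an oval. For all $q$ outside a
sparse set, every element of $\cL_q(\Omega)$ is a singularity of the wave
trace. Let $\Omega'$ be a second oval, and suppose that the two spectra can be
listed, in some order, as $\lambda_j^2$ and $\lambda_j'^2$ with}
\[
\sum_{\min(\lambda_j,\lambda_j')\le X}\min\big(1,|\lambda_j-\lambda_j'|\big)=o(X)
\qquad (X\to\infty). \tag{5}
\]
\emph{Then $\cL_q(\Omega)=\cL_q(\Omega')$ for all $q$ outside a sparse set, and
$c_k(\Omega)=c_k(\Omega')$ for every $k$.}

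\medskip
Isospectral ovals of course satisfy (5). More generally (5) holds if the two
spectra differ in $o(X)$ of the roughly $X^2$ frequencies up to $X$. This is
the threshold in D. Kelmer's multiplicity one theorem [5] for hyperbolic
manifolds. The Theorem does not recover $\cL_q$ for the exceptional $q$, and it
requires both domains to be ovals. It has the following consequences.

\medskip
\noindent\textbf{Corollary.} \emph{The curvature of an oval is bounded below
by a positive number depending only on its spectrum. Hence a path of smooth
isospectral domains which is continuous in the $C^2$ topology, and starts at
an oval, consists of ovals. Further, if an oval is isospectral to an ellipse of
any eccentricity, then for all $q$ outside a sparse set every point of its
boundary is a vertex of a $q$-gon.}

\medskip
Indeed, the Theorem together with (1) and (2) shows that the spectrum
determines $\ell$, $I$ and $J$. We have $J\ge72\int_0^\ell((\rho^{1/3})')^2ds$,
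and $\rho=\ell/2\pi$ at some point since $\int_0^\ell ds/\rho=2\pi$. Thus
Cauchy's inequality gives
$\rho^{1/3}\le(\ell/2\pi)^{1/3}+(\ell J/72)^{1/2}$ everywhere. Along an
isospectral path, being an oval is therefore both an open and a closed
condition. (A. Vig [11] uses the $c_k$ in this way for the marked length
spectrum.) For the last assertion we argue as in [4]. By Poncelet's theorem
$\cL_q$ is a single point for an ellipse when $q$ is large. The same then holds
for our oval outside a sparse set of $q$. For these $q$ the maximum and minimum
of $L_q$ agree, so that $L_q'$ vanishes identically.

\medskip
We turn to the proof of the Theorem. Call a bounded set of real numbers
\emph{thin} if, for every $\epsilon>0$ and all $0<\delta<1$, it can be covered
by $O_\epsilon(\delta^{-\epsilon})$ intervals of length $\delta$. The plan is to
show that the lengths which interfere with the $q$-gons form a thin set. Such
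a set may accumulate at $\ell$, but it can come close to only a few terms of
the sequence $\ell+c_1q^{-2}$.

For $c>0$ let $\cE_c$ be the set of lengths, not exceeding $\ell$, of those
periodic orbits all of whose chords have length at least $c$. We claim that
\[
\cE_c\ \text{is compact and thin.} \tag{6}
\]
Such an orbit has $n\le\ell/c$ reflections. It is a critical point of
\[
(s_1,\dots,s_n)\longmapsto\sum_{i\bmod n}|x(s_{i+1})-x(s_i)|
\]
in the compact set where every summand is at least $c$, and this function is
$C^\infty$ near that set. In particular $\cE_c$ is compact. Now Y. Yomdin's
quantitative Sard theorem [12] states that if a real function is $C^r$ near a
closed ball in $\mathbb R^n$, then its critical values on the ball can be
covered by $O(\delta^{-n/r})$ intervals of length $\delta$. We apply this to
finitely many balls, with $r$ arbitrarily large, and obtain (6). The usual
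form of Sard's theorem was used by J. De Simoi, V. Kaloshin and Q. Wei [2] to
show that the length spectrum has measure zero. That would not suffice here,
since a countable set could meet every $\cL_q$.

Next we consider orbits with a short chord. Let $\theta\in[0,\pi]$ be the angle
between a chord leaving $x(s)$ and the positive tangent, and let $d(s,\theta)$
be the length of the chord. Because the curvature is positive, $d$ and the
billiard map $B:(s,\theta)\mapsto(s_1,\theta_1)$ are smooth on the closed
annulus $(\mathbb R/\ell\mathbb Z)\times[0,\pi]$. The map $B$ fixes the two
boundary circles pointwise, and near $\theta=0$ we have
\[
d(s,\theta)=2\rho(s)\theta+O(\theta^2),\qquad \theta_1=\theta+O(\theta^2),
\]
with the corresponding formulae near $\theta=\pi$. It follows that
$\log(d\circ B/d)$ is smooth on the closed annulus and vanishes on its boundary,
so that it is $O(d)$. The consecutive chords $d_i$ of any orbit thus satisfy
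\[
|\log d_{i+1}-\log d_i|\le C d_i .
\]
On summing, we find that in a periodic orbit of length at most $\ell$ the
ratio of any two chords is at most $K=e^{C\ell}$.

Suppose that such an orbit has a chord shorter than $c$, where $c$ is small.
Then all its chords are shorter than $Kc$. Its angles are therefore all near
$0$ or all near $\pi$, and by reversing the orbit we may assume the former.
Each chord then advances along the boundary by a short arc, of length at most
$\frac32$ times that of the chord. The sum of these arcs is a positive multiple
of $\ell$ and is at most $\frac32\ell$, so it equals $\ell$. We have shown that
there is $c_0>0$ such that, for $0<c\le c_0$,
\[
\begin{gathered}
\text{a periodic orbit of length at most $\ell$ with a chord shorter than $c$}\\
\text{is a $q$-gon with $q\ge 2\ell/(3Kc)$.}
\end{gathered} \tag{7}
\]
By (1) and (7), for each $y<\ell$ the lengths of all periodic orbits in $(0,y]$
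lie in a single set $\cE_c$. They therefore form a compact thin set.

Since $c_1<0$ we may put, for $0<t<\ell$,
\[
u(t)=\Big(\frac{|c_1|}{\ell-t}\Big)^{1/2},\qquad
W_q=\{t:\ |u(t)-q|\le\tfrac12\}.
\]
For large $q$ the windows $W_q$ are adjacent intervals, of length
$\asymp q^{-3}$, which fill up a left neighbourhood of $\ell$. From (1) we have
\[
u(t)=q+O(1/q)\qquad\text{for } t\in\cL_q. \tag{8}
\]
Call $q$ \emph{good} if it is sufficiently large and $W_q$ does not meet
$\cE_{c_0}$. By (6) the set $\cE_{c_0}$ is covered by $O_\epsilon(Q^{3\epsilon})$
intervals of length $Q^{-3}$, and each of these meets $O(1)$ windows with
$q\le Q$. Hence the integers which are not good form a sparse set.

Any fixed $\cL_n$ is bounded away from $\ell$, since it consists of perimeters of
inscribed convex polygons with $n$ vertices. Together with (7) and (8), this
shows that for good $q$ the periodic orbits with length in $W_q$ are precisely
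the $q$-gons. Thus (3) is valid in the interior of $W_q$.

We now need a way of detecting singularities which is insensitive to the
changes allowed in (5). For $\phi\in C_c^\infty(0,\infty)$ put
\[
A(\phi,\lambda)=\int\phi(t)w(t)e^{-i\lambda t}\,dt,\qquad
M(\phi,X)=\frac1{\sqrt X}\int_1^X|A(\phi,\lambda)|\,\frac{d\lambda}{\sqrt\lambda}.
\]
Let $\cS(\Omega)$ be the set of $\tau>0$ such that every neighbourhood of $\tau$
supports some $\phi$ with $\liminf_{X\to\infty}M(\phi,X)>0$. If $\phi w$ is
smooth then $A(\phi,\lambda)$ decays rapidly and $M(\phi,X)\to0$. So
$\cS(\Omega)$ is contained in the singular support of $w$. We claim that
\[
\cS(\Omega)\cap W_q=\cL_q(\Omega)\qquad\text{for every good } q. \tag{9}
\]
This will give the first assertion of the Theorem. The left side of (9) is
contained in the right by the Poisson relation. For the other inclusion we use
a quantitative form of the positivity argument of [7] and [4], which goes back
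to H. Soga [9].

Fix a good $q$ and $\tau\in\cL_q$; no uniformity in $q$ will be needed. Let
$\phi\ge0$ be supported in the interior of $W_q$, with $\phi(\tau)>0$. Define a
finite positive measure $m$ on $\mathbb R$ by
\[
\int f\,dm=\int_0^\ell f(L_q(s))\,\phi(L_q(s))\,b_0(L_q(s),s)\,ds,
\]
and write $\widehat m(\lambda)=\int e^{-i\lambda t}dm(t)$. We insert (3) in the
definition of $A$, and write the real part as half the sum of the integral and
its conjugate. As $\lambda\to+\infty$ the conjugate contributes a rapidly
decaying amount. In the other term the phase is stationary in $(t,\xi)$ only at
$t=L_q(s)$, $\xi=\lambda$, and we obtain
\[
A(\phi,\lambda)=\pi\omega_q\lambda^{1/2}\,\widehat m(\lambda)+O(\lambda^{-1/2}).
\tag{10}
\]
Now $\tau=L_q(s_0)$ for some $s_0$ with $L_q'(s_0)=0$. Hence
$|L_q(s)-\tau|\le1/X$ on an interval about $s_0$ of length $\gg X^{-1/2}$, and so
$m([\tau-1/X,\tau+1/X])\gg X^{-1/2}$ for large $X$. Since $m$ is positive, the
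Fej\'er kernel gives
\[
\frac1{\sqrt X}\ll\int\Big(\frac{\sin(X(t-\tau)/2)}{X(t-\tau)/2}\Big)^2dm(t)
=\frac1X\int_{-X}^{X}\Big(1-\frac{|\lambda|}{X}\Big)e^{i\lambda\tau}
\widehat m(\lambda)\,d\lambda
\le\frac2X\int_0^X|\widehat m(\lambda)|\,d\lambda .
\]
By (10) the last integral is $\ll\sqrt X\,M(\phi,X)+\log X$. Therefore
$M(\phi,X)\gg1$ for all large $X$. As the support of $\phi$ may be as small as we
please, $\tau\in\cS(\Omega)$, and (9) is proved.

Next we show that (5) implies
\[
\cS(\Omega)=\cS(\Omega'). \tag{11}
\]
Fix $\phi$, and put $H(\lambda,y)=\int\phi(t)\cos(yt)e^{-i\lambda t}dt$, so that
$A(\phi,\lambda)=\sum_jH(\lambda,\lambda_j)$. For $\lambda,y\ge0$ both $H$ and
$\partial H/\partial y$ are $\ll(1+|\lambda-y|)^{-10}$. Write
$\mu_j=\min(\lambda_j,\lambda_j')$ and $e_j=\min(1,|\lambda_j-\lambda_j'|)$. We
use the mean value theorem when $e_j<1$, and estimate the two terms separately
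when $e_j=1$. This gives
\[
\int_1^X|H(\lambda,\lambda_j)-H(\lambda,\lambda_j')|\,\frac{d\lambda}{\sqrt\lambda}
\ll\begin{cases} e_j\,\mu_j^{-1/2}&\text{if }\mu_j\le2X,\\
\sqrt X\,\mu_j^{-10}&\text{if }\mu_j>2X.\end{cases}
\]
By Weyl's law there are $O(Y^2)$ indices with $\mu_j\le Y$, so the terms with
$\mu_j>2X$ contribute $O(1)$ in all. By (5) and partial summation the others
contribute $o(\sqrt X)$. Thus the quantities $M(\phi,X)$ for $\Omega$ and
$\Omega'$ differ by $o(1)$, which proves (11). Write $\cS$ for the common set.

It remains to recover from $\cS$ the labelling by $q$. For $y<\ell$ the set
$\cS\cap(0,y]$ is thin, by the Poisson relation and the remark after (7). On the
other hand, (8) and (9) show that the good $q$ in $[Q,2Q]$ supply $\gg Q$ points
of $\cS\cap(0,\ell)$ at mutual distances $\gg Q^{-3}$. So $\cS\cap(0,\ell]$ is not
thin. Thus $\ell$ is the supremum of those $y$ for which $\cS\cap(0,y]$ is thin,
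and the two ovals have the same perimeter.

Let $u$ still denote the function attached to $\Omega$, and put
$\alpha=(c_1(\Omega)/c_1(\Omega'))^{1/2}$. The function attached to $\Omega'$ is
then $u/\alpha$, so that $u=\alpha n+O(1/n)$ on $\cL_n(\Omega')$. Since both
exceptional sets are sparse, there are arbitrarily large $q$ such that every
window of either oval which meets the range $q-1\le u\le q+2$ is good. Let $q$
tend to infinity through such values. By (8) and (9) for $\Omega$, the set
$u(\cS\cap(0,\ell))$ has points within $o(1)$ of $q$ and of $q+1$, and all its points in
$[q,q+1]$ are within $o(1)$ of an endpoint. By the same facts for $\Omega'$, each
of its points in our range is within $o(1)$ of a multiple of $\alpha$, and each
multiple of $\alpha$ in $[q,q+1]$ is within $o(1)$ of one of its points. It
follows that $q$ and $q+1$ are within $o(1)$ of consecutive multiples of
$\alpha$. Hence $\alpha=1$.

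The two ovals therefore have the same windows $W_q$. If $q$ is good for both,
then (9) gives
\[
\cL_q(\Omega)=\cS\cap W_q=\cL_q(\Omega').
\]
These sets are not empty, and we may let $q\to\infty$ through such values in
(1). This gives $c_k(\Omega)=c_k(\Omega')$ for every $k$, and completes the proof
of the Theorem.

\medskip
Lastly we construct an oval for which (4) fails. Choose a smooth, positive, even
function $R(\psi)$ of period $\pi$, equal to $1$ near $\psi=0$, with
\[
\int_0^{\pi/2}R(\psi)\,d\psi=2,\qquad\int_0^{\pi/2}R(\psi)\sin\psi\,d\psi=1 .
\]
To do this, start with a function having the other properties and a very small
integral. Then add suitable positive multiples of two even $\pi$-periodic bumps,
supported where $0<|\sin\psi|<\frac14$ and where $|\sin\psi|>\frac34$. Let $h$ be
the solution of $h+h''=R$ with period $\pi$. It is even, and integration by parts
gives $h(0)=\int_0^{\pi/2}R\sin\psi\,d\psi=1$. Thus $h=1$ on an interval about
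$0$.

Let $\chi$ be an even smooth cutoff supported in this interval and equal to $1$
near $0$. Let $g$ be the function of period $\pi$ which equals
$\chi(\psi)e^{-1/\psi^2}\sin(1/\psi)$ for $|\psi|\le\pi/2$. It is smooth and odd, and
it has critical points $\psi_n\to0$ with $g(\psi_n)<0$. For small $\eta>0$ the
function $h+\eta g$ is the support function of a centrally symmetric oval, of
perimeter $\int_0^{2\pi}(h+\eta g)\,d\psi=8$. For large $n$, $\psi_n$ is a
critical point of this support function. So the chord through the centre in the
direction $\psi_n$ is normal to the boundary at both ends, and has length
$2(1+\eta g(\psi_n))$. The orbit which runs back and forth along it twice goes
around twice, and has length $8(1+\eta g(\psi_n))$. These lengths tend to $8$
from below, so (4) fails.

\end{document}
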